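\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,width=6in,height=9in,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\er}{\mathsf e}

\title{Boundary regularity for Allen--Cahn sections and Plateau's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study critical sections of the Allen--Cahn energy on a line bundle which twists around a codimension-two submanifold $\Gamma\subset\R^n$. In every dimension, we prove that if the energy density is close to $1/2$, then the nodal set is a smooth hypersurface with boundary $\Gamma$ whose curvature is bounded independently of $\eps$. In particular, for every closed curve in $\R^3$ and all small $\eps$, the nodal set of a minimizer is a smooth surface isotopic to a solution of Plateau's problem. The curvature bound is optimal, since $C^2$-convergence fails at the boundary even for minimizers. For $n\le3$ the density need only be less than $3/2$, and this is also optimal: we show that the punctured plane carries exactly two stable sections, one of which is a triple junction.
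\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\R^n$ be a smooth submanifold of codimension two, and let $L$ be the flat real line bundle over its complement which is nontrivial on every small loop linking $\Gamma$. Fr\"ohlich and Struwe \cite{FS} proposed to approach Plateau's problem through the energy
\[E_\eps(u)=\int \eps\frac{|\nabla u|^2}{2}+\frac{W(u)}{\eps}\,dx,\qquad W(u)=\tfrac14(1-|u|^2)^2,\]
of sections of $L$. We call $u$ \emph{critical} if it solves $\eps^2\Delta u=(|u|^2-1)u$ away from $\Gamma$ and has locally finite energy up to $\Gamma$. It is \emph{stable} if the second variation is nonnegative. Its \emph{nodal set} is $Z(u):=\{u=0\}\cup\Gamma$.

Guaraco and Lynch \cite[Theorems 1.1 and 1.2]{GL} extended the theory of Hutchinson--Tonegawa \cite{HT} to this setting. Suppose that
\begin{equation}\label{seq}
u_k\text{ is critical for }E_{\eps_k},\quad \eps_k\to0,\quad \sup|u_k|+E_{\eps_k}(u_k)\le C .
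\end{equation}
They showed that, along a subsequence, the energy measures converge to $\sigma_0\|V\|$, where $V$ is an integer rectifiable varifold, stationary for variations tangent to $\Gamma$. Here $\sigma_0$ is the energy of the heteroclinic $g(t)=\tanh(t/\sqrt2)$. Moreover, the sets $\{|u_k|\le 1/2\}$ converge to $\supp\|V\|\supset\Gamma$ in the local Hausdorff sense. For minimizers in $\R^3$ they deduced from Allard's boundary regularity theorem \cite{Al} that $\supp\|V\|$ is a smooth solution of Plateau's problem.

These results concern only the limit. In \cite[Remark 6.7]{GL} it is asked whether the nodal set of a minimizing or stable section is itself a hypersurface with boundary, at least for $n=3$ and small $\eps$. In the interior, estimates for nodal sets are known from \cite{CC,Sa,Wa,WW,CM}, and Neumann boundaries were treated in \cite{DDPS}. At $\Gamma$, the closest work is that of Badran, del Pino and Guaraco \cite{BPG}, in dimension two. They showed that there is a unique solution $U$ on $\R^2\setminus\{0\}$ whose nodal set is a given half-line, that it is stable and nondegenerate, and they used it in a gluing construction. They asked whether $U$ is the only stable solution, and whether the interior $C^{2,\theta}$-estimates of \cite{WW} hold up to $\Gamma$. We answer these three questions.

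Write $x=(z,y)\in\R^2\times\R^{n-2}$ and $z=(s,t)=re^{i\theta}$, and put
\[\Gamma_0=\{z=0\},\qquad P=\{t=0,\ s\ge0\},\qquad \Theta(u,x,R)=\frac{E_\eps(u,B_R(x))}{\sigma_0\omega_{n-1}R^{n-1}}.\]
We say $\Gamma$ is \emph{$\delta$-flat} in $B_1$ if, after a rotation, it is given there by $z=\gamma(y)$, with $\gamma(0)=0$ and $\|\gamma\|_{C^{\lceil1/\delta\rceil}}\le\delta$. Our main result assumes neither stability nor minimality.

\begin{theorem}\label{main}
For $n\ge2$ and $\eta>0$ there is $\delta>0$ with the following property. Let $\Gamma$ be $\delta$-flat in $B_1$, and let $u$ be critical for $E_\eps$ in $B_1\setminus\Gamma$, with
\[\eps\le\delta,\qquad \Theta(u,0,1)\le\tfrac12+\delta.\]
Then in $B_{1/2}$ the set $Z(u)$ is a smooth embedded hypersurface with boundary $\Gamma$. It is the graph of a single function $h$, over a subset of a hyperplane, and $|\nabla h|+|D^2h|\le\eta$.
\end{theorem}

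The proof rests on a rigidity theorem, in which $U$ is regarded as independent of $y$.

\begin{theorem}\label{liouville}
If $u$ is critical for $E_1$ in $\R^n\setminus\Gamma_0$ and $\liminf_{R\to\infty}\Theta(u,0,R)\le\frac12$, then $u=\pm U$ up to a rotation about $\Gamma_0$.
\end{theorem}

For sequences we obtain the following strengthening of the convergence theorem of \cite{GL}.

\begin{theorem}\label{conv}
There are constants $\Theta_n>1/2$, with $\Theta_2=\Theta_3=3/2$, such that the following holds. Let $u_k$ and $V$ be as above, and let $p\in\Gamma$ satisfy $\Theta^{n-1}(\|V\|,p)<\Theta_n$. Then in a neighbourhood of $p$:
\begin{enumerate}[(i)]
\item $V$ is a smooth minimal hypersurface $\Sigma$ with boundary $\Gamma$ and multiplicity one.
\item For large $k$, the $Z(u_k)$ are smooth hypersurfaces with boundary $\Gamma$ and uniformly bounded curvature. They converge to $\Sigma$ in $C^{1,\alpha}$ for every $\alpha<1$.
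\item If the mean curvature vector of $\Gamma$ at $p$ is not tangent to $\Sigma$, then no subsequence of $Z(u_k)$ converges in $C^2$ near $p$.
\end{enumerate}
\end{theorem}

Thus $C^{1,1}$ is the best uniform estimate at the boundary: the curvature has no uniform modulus of continuity. Allard's regularity theorem is not used in the proof.

\subsection{Minimizing sections and Plateau's problem}
For compact $\Gamma$ and $n\ge3$, minimizers of $E_\eps$ exist and satisfy \eqref{seq}, by \cite[Section 6]{GL}.

\begin{theorem}\label{plateau}
Let $\Gamma\subset\R^n$ be compact, $n\ge3$, let the $u_k$ be minimizers, and put $\Sigma=\supp\|V\|$. There is a closed set $S\subset\Sigma$, with $\dim(S\cap\Gamma)\le n-4$ and $\dim(S\setminus\Gamma)\le n-8$, away from which conclusions (i) and (ii) of Theorem~\ref{conv} hold locally.

Suppose that $n=3$, or that $n\le7$ and $\Gamma$ lies in a strictly convex hypersurface. Then there are $\eps_0(\Gamma)>0$ and $C(\Gamma)$ such that, for $\eps<\eps_0$, the nodal set of every minimizer of $E_\eps$ is a compact smooth embedded hypersurface with boundary $\Gamma$. Its curvature is at most $C$, and it is isotopic relative to $\Gamma$ to a solution of Plateau's problem.
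\end{theorem}

The bound $n-4$ comes from the usual dimension reduction. It is attained by $\mathbb{RP}^2\subset\R^4$, which bounds no hypersurface, as noted in \cite{GL}.

\subsection{Stable sections}
Let $Y$ be the section obtained by odd reflection of the positive solution in the sector $0<\theta<2\pi/3$ with zero boundary values. This is the construction used for saddle solutions in \cite{DFP}. The nodal set of $Y$ consists of three half-lines.

\begin{theorem}\label{stable}
Up to rotation and sign, the stable critical sections for $E_1$ on $\R^2\setminus\{0\}$ are exactly $U$ and $Y$.
\end{theorem}

In any dimension the sections $Y(z/\eps)$ are therefore stable, with locally bounded energy. Their nodal sets, and their limit, consist of three half-planes meeting along $\Gamma_0$. So in the local setting of \cite{GL} stability does not imply boundary regularity, and the constant $3/2$ in Theorem~\ref{conv} is optimal. We do not determine the best $\Theta_n$ for $n\geq4$, nor do we classify stable sections for $n\ge3$.

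\subsection{Key steps in the proofs}
Once $Z(u)$ is known to be a graph, $|u|$ is a positive solution of a Dirichlet problem in its complement. This problem is coercive, so $|u|$ is close to a copy of $U$ bent along $Z(u)$. As in \cite{Wa}, we then use the stress-energy tensor to get an equation for the graph. It controls the curvature on average at scales much larger than $\eps$. A Liouville theorem for the linearisation at $U$ carries this control down to scale $\eps$ (Section~\ref{curvature}).

In Theorem~\ref{liouville} nothing is known in advance near $\Gamma_0$, and the nodal set might spiral. Conservation of angular momentum gives an elliptic equation for its angle, posed in $\R^3\times\R^{n-2}$. There the unknown region surrounds a set of codimension three and is negligible at large scales. So the angle converges, and a form of the moving plane method \cite{GNN} finishes the proof (Section~\ref{regularity}). Theorem~\ref{stable} is proven by studying the nodal sets of the derivatives of $u$ (Section~\ref{stablesec}).

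\section{A priori estimates for critical sections}

When $\eps$ is not displayed, we have rescaled so that $\eps=1$. We write $W'(u)=(|u|^2-1)u$ and $W''(u)=3|u|^2-1$. The stress-energy tensor
\[T=\big(\tfrac12|\nabla u|^2+W(u)\big)I-\nabla u\otimes\nabla u\]
of a critical section is divergence-free away from $\Gamma$.

Since $\Gamma$ has zero capacity, Kato's inequality shows that $|u|$ is a weak subsolution across $\Gamma$. Comparison with $1+CR/(R^2-|x|^2)$ in $B_R$ gives $|u|\le1+C/\dist(\cdot,\partial B_R)$. Hence entire solutions satisfy $|u|\le1$, and we may always assume $|u|\le2$.

\subsection{Derivative estimates at the boundary}
Take Fermi coordinates $(z,y)$ along $\Gamma$ and put $z=\zeta^2$. A section $w$ lifts to a function $\tilde w(\zeta,y)$ which is odd in $\zeta$. Part (a) of the next lemma is \cite[Theorem 3.2]{FS} and \cite[Proposition 3.1]{GL}. We recall the argument because we also need (b).

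\begin{lemma}\label{lift}
Suppose the metric in Fermi coordinates is close to the Euclidean one, with bounded derivatives.
\begin{enumerate}[(a)]
\item The lift of a critical section is smooth, with local bounds on all derivatives.
\item If $w\in W^{1,2}$ solves $\Delta w=qw+f$, where $\tilde q$ and $|\zeta|^2\tilde f$ are smooth, then $\tilde w$ is smooth. Its derivatives are locally bounded in terms of $\|w\|_{L^2}$ and the derivatives of $\tilde q$ and $|\zeta|^2\tilde f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The metric is $|dz+iA_a(y)z\,dy^a|^2+g_{ab}(z,y)dy^ady^b$. With $j=\sqrt{\det g_{ab}}$ and $D_a=\partial_{y_a}-A_a\partial_\theta$,
\begin{equation}\label{lifted}
4|\zeta|^2\Delta=j^{-1}\Div_\zeta(j\nabla_\zeta)+4|\zeta|^2j^{-1}D_a(jg^{ab}D_b),
\end{equation}
which has smooth coefficients in $(\zeta,y)$. The weak equation holds across $\Gamma$. Caccioppoli's inequality and difference quotients in $y$ bound all $y$-derivatives in $W^{1,2}_{\rm loc}$. In (a) one uses $\|u^3\|_{H^k_y}\le C\|u\|_\infty^2\|u\|_{H^k_y}$, and in (b) that $f$ and its $y$-derivatives are $O(r^{-1/2})$. By conformal invariance of the Dirichlet integral in $z$, all $y$-derivatives of the lift lie locally in $L^2_yH^1_\zeta$. For fixed $y$, \eqref{lifted} is elliptic in $\zeta$, and the terms containing $\partial_y$ involve at most one $\zeta$-derivative. Induction on the number of $\zeta$-derivatives completes the proof.
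\end{proof}

\subsection{Estimates away from the nodal set}

\begin{lemma}\label{decay}
If $u$ is critical and $B_R(x)\cap Z(u)=\emptyset$ with $R\ge1$, then $|1-|u(x)||+|\nabla u(x)|\le Ce^{-cR}$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the first Dirichlet eigenfunction of a ball of large fixed radius $K$, with maximum $1$. Then $\tau\varphi$ is a subsolution for $0\le\tau\le 0.9$. Increasing $\tau$ from $0$ shows that $|u|\ge0.9$ in $B_{R-K}(x)$. There $v=|u|-1$ solves $\Delta v=qv$ with $q\geq1$, and an exponential barrier applies.
\end{proof}

The following is a quantitative form of the uniqueness theorem of Brezis--Oswald \cite{BO}.

\begin{lemma}\label{coercive}
Let $a>0$ be a bounded solution of $\Delta a=W'(a)$ in an open set $D$. Let $b\ge0$ be bounded, and suppose the measure of $\{b<\tau\}\cap D$ in a unit cube tends to $0$ with $\tau$, uniformly over cubes. Put $q=a^2+ab+b^2-1$. Then
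\[Q(v):=\int|\nabla v|^2+qv^2\ge c\|v\|_{W^{1,2}}^2\qquad\text{for }v\in W^{1,2}_0(D).\]
Moreover, let $\Delta w=qw+\Div G+f$ in $D$, let $\chi$ be a Lipschitz cutoff with $\chi w\in W_0^{1,2}(D)$, and let $|\nabla\psi|\le c_0$. Then
\begin{equation}\label{weighted}
\int\chi^2e^{2\psi}(|\nabla w|^2+w^2)\le C\int e^{2\psi}\big(|\nabla\chi|^2w^2+\chi^2(|G|^2+f^2)\big).
\end{equation}
The positive constants $c,c_0,C$ depend only on $n$ and the modulus in the hypothesis on $b$.
\end{lemma}

\begin{proof}
Since $a$ is a positive solution of $\Delta a=(a^2-1)a$, we have $\int|\nabla v|^2+(a^2-1)v^2\ge0$. Hence $Q(v)\ge\int b^2v^2$. The H\"older and Sobolev inequalities on unit cubes give $\int v^2\le\tau^{-2}Q(v)+\frac14\|v\|^2_{W^{1,2}}$ for small $\tau$. Combine this with $\|v\|^2_{W^{1,2}}\le Q(v)+2\int v^2$. For \eqref{weighted}, test the equation with $\chi^2e^{2\psi}w$ and absorb the terms containing $\nabla\psi$.
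\end{proof}

Note that $W'(a)-W'(b)=q(a-b)$. Taking $\psi=-c_0|x|$, we see that such a $b$, if it is a solution with the same boundary values as $a$, equals $a$. Now take $b=a$. Then a solution of $\Delta w=W''(a)w$ of polynomial growth vanishes if it vanishes on $\partial D$. Using $w_-$ in place of $w$, it is nonnegative if it is so on $\partial D$.

\subsection{Energy monotonicity and compactness}
Let $\xi=\frac12|\nabla u|^2-W(u)$, and let $\rho$ be the distance to the union of $\Gamma$ and the boundary of the domain. By \cite[Proposition 3.5]{GL} for large $\rho$, and by Lemma~\ref{lift} otherwise, $\xi\le C\rho^{-3/2}$. The formula of \cite[Proposition 3.3]{GL} states that, for $p\in\Gamma$, the derivative of $e^{\Lambda R}\Theta(u,p,R)$ is at least $-Ce^{\Lambda R}R^{-n}\int_{B_R(p)}\xi_+$. Its proof gives $\Lambda\le C\delta$ when $\Gamma$ is $\delta$-flat in $B_1$. Restoring $\eps$, we get
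\begin{equation}\label{mono}
\Theta(u,p,R_1)\le(1+C\delta)\Theta(u,p,R_2)+C(\eps/R_1)^{1/2}
\end{equation}
for $p\in\Gamma\cap B_{7/8}$ and $\eps\le R_1\le R_2\le1/16$. For entire solutions with $\Gamma=\Gamma_0$ this holds with $\delta=0$ and no upper bound on $R_2$. If $B_{2R_2}(x)$ lies in the domain and misses $\Gamma$, and $R_2\ge\max\{R_1,\eps\}$, the interior formula gives
\begin{equation}\label{monoint}
\Theta(u,x,R_1)\le\Theta(u,x,R_2)+C(\eps/R_2)^{1/2}.
\end{equation}

Away from $\Gamma$ we use \cite[Theorem 1]{HT}. Under locally uniform bounds as in \eqref{seq}, the energy measures subconverge to $\sigma_0\|V\|$ with $V$ stationary and integral, and $|u_k|\to1$ locally uniformly off $\supp\|V\|$. Almost everywhere, the multiplicity is odd exactly where $\lim u_k$ changes sign.

\begin{lemma}\label{compact}
Let $u_k$ be critical in $B_1\setminus\Gamma_k$, with $\eps_k\to0$. Suppose either that $\Gamma_k$ is $\delta_k$-flat with $\delta_k\to0$ and $\limsup\Theta(u_k,0,1)\le\frac12$, or that $\Gamma_k=\emptyset$, $u_k(0)=0$ and $\limsup\Theta(u_k,0,1)\le1$. Then along a subsequence the energy measures converge to $\sigma_0$ times the area measure of a half-hyperplane, respectively a hyperplane. The sets $Z(u_k)$ converge to it in the local Hausdorff sense.
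\end{lemma}

\begin{proof}
In the second case the monotonicity formula shows that $V$ is a cone of density one at every point of its support. It is therefore invariant along its support, which is a hyperplane. The sign of $u_k$ changes across it, which gives the Hausdorff convergence.

In the first case we may assume $\Gamma_k\to\Gamma_0$. For large $k$, $u_k$ vanishes somewhere on each circle $\{r,y\text{ constant}\}$. So the $1$-Lipschitz map $(z,y)\mapsto(r,0,y)$ sends $\supp\|V\|\setminus\Gamma_0$ onto $P\cap B_1\setminus\Gamma_0$. The area formula gives $\|V\|(B_1\setminus\Gamma_0)\ge\omega_{n-1}/2$, so equality holds. Thus no energy is left on $\Gamma_0$, and almost every tangent plane is orthogonal to $\partial_\theta$. Stationarity for the fields $\varphi\partial_r$ and $\varphi\partial_{y_a}$ now gives $\|V\|=dr\,dy\,d\nu(\theta)$ for a probability measure $\nu$. By integrality $\nu$ is a point mass. The zeros on circles give the Hausdorff convergence.
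\end{proof}

\section{The model sections}

Let $\alpha=2\pi$ or $2\pi/3$. Minimizing in $\{0<\theta<\alpha\}\cap B_R$ with zero boundary values and letting $R\to\infty$ gives a solution in the sector. By Lemma~\ref{decay} and Harnack's inequality, it is bounded below at each positive distance from the boundary. By Lemma~\ref{coercive} it is the only positive solution, so it is symmetric about the bisector. As $2\pi/\alpha$ is odd, odd reflection defines a section. These sections are $U$ and $Y$.

We represent sections by functions on the complement of $P$, so that $U$ is positive and even in $t$. Apply \eqref{weighted} to $U-g(t)$ in $\{s,t>0\}$, with $\psi=-c_0|x-x_0|$. Together with Lemmas~\ref{lift} and \ref{decay}, this shows that $U-g(|t|)$ and its derivatives are $O(e^{-cr})$ for $s\ge1$, and that
\begin{equation}\label{Ubounds}
|\nabla U|\le C(1+r^{-1/2})e^{-c\dist(z,P)},\qquad |U_s|\le C(1+r^{-1/2})e^{-cr}.
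\end{equation}
In the same way, $|Y|$ approaches the heteroclinic profile exponentially along its three half-lines.

\begin{lemma}\label{nodal}
If $\tilde u_k\to\tilde U$ smoothly on compact sets, then on compact sets the $Z(u_k)$ are eventually graphs $t=h_k(s,y)$ over $P$, smooth up to $s=0$, and $h_k\to0$ smoothly. If also $(\tilde u_k-\tilde U)/\kappa_k\to\tilde w$ smoothly, where $\kappa_k\to0$, then $h_k/\kappa_k\to-w/U_t$ smoothly on $P$.
\end{lemma}

\begin{proof}
The function $\tilde U$ vanishes on $\{\zeta_2=0\}$ and is positive above it. Hopf's lemma gives $\partial_{\zeta_2}\tilde U>0$ there, including at $\zeta=0$. So $\tilde u_k$ vanishes on a graph over $\{\zeta_2=0\}$, which is odd in $\zeta_1$. By Whitney's theorem on even functions, it has the form $\zeta_2=\zeta_1\phi_k(\zeta_1^2,y)$ with $\phi_k\to0$ smoothly. Thus $Z(u_k)$ is parametrised by $(\tau(1+i\phi_k(\tau,y))^2,y)$, $\tau\ge0$. The last claim follows from the implicit function theorem and the identity $U_t=\partial_{\zeta_2}\tilde U/2\zeta_1$ on $P$.
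\end{proof}

\subsection{Moving planes}

\begin{lemma}\label{planes}
Let $u$ be critical in $\R^n\setminus\Gamma_0$. Suppose that for each $\beta>0$ there is $K$ such that $Z(u)\cap\{r\ge K\}\subset\{|\theta|\le\beta\}$. Then $u=\pm U$. Moreover, $U_t>0$ for $t>0$.
\end{lemma}

\begin{proof}
Fix a unit vector $e\in\R^2$ with negative $s$-component. Let $H_\lambda=\{z\cdot e>\lambda\}$, and let $x^\lambda$ be the reflection of $x$ in $\partial H_\lambda$. Trivialise $L$ over $H_0$. By Lemma~\ref{decay} we may assume $u\to1$ uniformly as $r\to\infty$ in $H_0$. Choose $K$ so that $u\ge0.9$ in $H_0\cap\{r\ge K\}$. We claim that for all $\lambda>0$,
\[v_\lambda(x):=u(x)-|u(x^\lambda)|\ge0\quad\text{in }\overline{H_\lambda}.\]
It suffices to check this where $r\le K$. Indeed, at points with $r\ge K$ and $v_\lambda<0$ we have $\Delta v_\lambda=qv_\lambda$ with $q\ge1$, and the maximum principle for bounded functions applies. In particular the claim holds for $\lambda>K$.

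Suppose the claim holds for $\lambda\ge\lambda_0>0$, but $v_{\lambda_j}(x_j)<0$ for some $\lambda_j\uparrow\lambda_0$ and $x_j\in\overline{H_{\lambda_j}}\cap\{r\le K\}$. Translate in $y$ and pass to a limit, still called $u$, with $x_j\to x_\infty$. Then $v:=v_{\lambda_0}\ge0$ in $\overline{H_{\lambda_0}}$, $v(x_\infty)=0$, and $u\to1$ as $r\to\infty$ in $H_0$. Hence $u>0$ in $H_{\lambda_0}$.

Near a zero of $v$ in $H_{\lambda_0}$, both terms of $v$ are solutions. So the zero set of $v$ is open and closed. Since $v>0$ on the reflection of $\Gamma_0$, we get $v>0$ in $H_{\lambda_0}$.

Next, $u>0$ on $\partial H_{\lambda_0}$. Otherwise, near a zero, $u(x)+u(x^{\lambda_0})$ is nonnegative on both sides of $\partial H_{\lambda_0}$ and solves a linear equation. It then vanishes identically near that point, contradicting $v>0$.

Hopf's lemma now gives $\partial_eu>0$ on $\partial H_{\lambda_0}$. As $x_\infty\in\partial H_{\lambda_0}$, this contradicts $v_{\lambda_j}(x_j)<0$ and proves the claim.

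Thus $u>0$ and $\partial_eu\ge0$ in $H_0$. As $e$ varies, these half-spaces cover the complement of $P$. Every circle about $\Gamma_0$ contains a zero, so $Z(u)=P$, and $|u|=U$ by Lemma~\ref{coercive}. Letting $e\to(0,1)$ gives $U_t\ge0$ for $t>0$, and the inequality is strict by the maximum principle.
\end{proof}

\subsection{Jacobi fields}
Let $N=\{t=0,\ s\le0\}\subset\R^2$. A section is the sum of a part even in $t$, which vanishes on $P$, and a part odd in $t$, which vanishes on $N$. The second variations at $U$ and at $Y$ split accordingly. Let $Q$ denote either of them. If a Jacobi field $\varphi$ has no zeros off $P$ (or off $N$), then
\begin{equation}\label{ground}
Q(v)\ge\int\varphi^2|\nabla(v/\varphi)|^2
\end{equation}
for all compactly supported $v\in W^{1,2}$ vanishing on $P$ (or on $N$). For $U$, even sections are handled by Lemma~\ref{coercive} and odd ones by $\varphi=U_t$. So $U$ is stable, as was first shown in \cite{BPG}. The next lemma extends their nondegeneracy theorem. Put $\mathcal L=\Delta-W''(U)$.

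\begin{lemma}\label{jacobi}
Let $w\in W^{1,2}_{\rm loc}(\R^n)$ be a section with $\mathcal Lw=0$, whose $L^2(B_R)$-norm grows polynomially. Then $w$ is a polynomial in $y$. If it is independent of $y$, it is a multiple of $U_\theta=sU_t-tU_s$. Similarly, a solution of $\Delta w=W''(g(t))w$ of polynomial growth is a polynomial in $(s,y)$.
\end{lemma}

\begin{proof}
Stability on each slice gives $\int|\nabla_y(\chi w)|^2\le Q(\chi w)=\int w^2|\nabla\chi|^2$. So each $y$-derivative lowers the rate of growth by one, and $w$ is a polynomial in $y$. The same argument applies to $g$.

Now let $n=2$. The even part of $w$ vanishes by Lemma~\ref{coercive}. Since $W''(U)\ge1$ far from $P$, we have $|w|\le C(1+r)^Ce^{-c\dist(z,P)}$. Trivialising $L$ over $\{s\ge1\}$, we find there that
\[w_{ss}+w_{tt}-W''(g)w=O(e^{-cr}).\]
Write $w=a(s)g'(t)+w^\perp$ with $w^\perp\perp g'$ in $L^2(dt)$. Then $a''=O(e^{-cs})$, so $a=bs+O(1)$. By the spectral gap, $M(s)=\|w^\perp(s,\cdot)\|^2_{L^2}$ satisfies $M''\ge cM-C$. Having polynomial growth, $M$ is bounded. After subtracting $bU_\theta$ we therefore have $\int_{B_R}w^2\le CR$. Then $Q(\chi_Rw)\to0$ for standard cutoffs $\chi_R$, and \eqref{ground} shows that $w$ is a multiple of $U_t$. But $w$ is bounded near $0$ and $U_t$ is not, so $w=0$.
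\end{proof}

\section{Curvature estimates}\label{curvature}

Write $x'=(s,y)$ and $m=n-1$. Let $\kappa$ and $\delta$ be small, and let $\kappa^{-1/2}\le\Lambda\le\kappa^{-1}$. We consider a critical section for $E_1$ in the cylinder $\{|x'|,|t|<3\Lambda\}$, in which
\begin{equation}\label{H}
\begin{gathered}
\Gamma=\{z=\gamma(y)\},\qquad Z(u)=\{t=h(x'),\ s\ge\gamma_1(y)\},\\
h(0)=0,\quad\nabla h(0)=0,\quad \gamma_1(0)=-d\le0,\quad\nabla\gamma_1(0)=0,\\
|\nabla h|+|\nabla\gamma|\le\delta,\qquad|D^2h|+|D^2\gamma|\le C\kappa .
\end{gathered}
\end{equation}
Here $h$ has been extended to a $C^{1,1}$ function for all $x'$. We also allow $\Gamma=\emptyset$, with $Z(u)$ the whole graph. In that case $d=\infty$, and $U(s,t)$ is replaced below by $g(|t|)$. Put
\[\hat s=s-\gamma_1(y),\quad \hat t=t-h(x'),\quad b=U(\hat s,\hat t),\quad \er(R)=\kappa R^{1/2}+\delta^{1/2}(\kappa R)^{3/2}.\]

\begin{lemma}\label{approx}
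Under \eqref{H}, the function $w=|u|-b$ satisfies
\[\int_{\{|x'|<R,\ |t|<2\Lambda\}}|\nabla w|^2+w^2\le CR^m\er(R)^2\qquad\text{for }1\le R\le\Lambda.\]
\end{lemma}

\begin{proof}
Evaluate the derivatives of $U$ at $(\hat s,\hat t)$. Away from $Z(u)$, the chain rule gives
\[\Delta b-W'(b)=-U_t\Delta h+\partial_t\Big(|\nabla h|^2U_t-(h_s+\nabla h\cdot\nabla\hat s)U_s\Big)-\Div(U_s\nabla\gamma_1).\]
So $\Delta w=qw+\Div G+f$, with $q$ as in Lemma~\ref{coercive} for $a=|u|$, and
\[|G|+|f|\le C(\kappa+|\nabla h|^2)|\nabla U|+C\kappa|x'||U_s|.\]
By \eqref{Ubounds}, the integrals of $|\nabla U|^2$ and $U_s^2$ in $t$ are at most $C(1+\log_+|\hat s|^{-1})$, with an additional factor $e^{-c|\hat s|}$ for $U_s^2$. Also $|\nabla h|^4\le C\delta(\kappa|x'|)^3$. Hence
\[\int_{\{|x'|<R\}}|G|^2+f^2\le CR^m(\kappa^2+\delta\kappa^3R^3+\kappa^2R)\le CR^m\er(R)^2.\]
Since $w=0$ on $Z(u)$, we may apply \eqref{weighted} with $\psi=-c_0(|x'|-R)_+$ and with $\chi$ cutting off between $2\Lambda$ and $5\Lambda/2$. On the support of $\nabla\chi$, either the weight or $w$ is $O(e^{-c\Lambda})$, the latter by Lemma~\ref{decay}. This contribution is negligible, as $\Lambda\ge\kappa^{-1/2}$.
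\end{proof}

Suppose $\Gamma=\emptyset$. Since $u$ and $g(t)$ are both solutions and $|h|\le C\kappa|x'|^2$, interior estimates give, for small $\kappa$ and a suitable choice of sign,
\begin{equation}\label{profile}
|u-g(t)|+|\nabla(u-g(t))|\le\kappa^{9/10}\quad\text{in }B_{|\log\kappa|^2}.
\end{equation}

\begin{lemma}\label{linearise}
Let $u_k$ satisfy \eqref{H} with $\kappa=\kappa_k\to0$, $\gamma(0)=0$ and $\nabla\gamma(0)=0$. Suppose $D^j\gamma=O(\kappa^{j-1})$ for $j\ge2$, and $\Delta\gamma(0)/\kappa\to H\in\R^2$. Then in Fermi coordinates the lifts of $(u_k-U)/\kappa$ subconverge smoothly, for a suitable choice of sign. The limit is the lift of a section $w$ of polynomial growth with $\mathcal Lw=H\cdot\nabla_zU$. Moreover $(h-\gamma_2)/\kappa\to-w/U_t$ smoothly on $P$.
\end{lemma}

\begin{proof}
In Fermi coordinates we have $(\hat s,\hat t)=z+O(\kappa R|z|)$ on $B_R$, and $|z||\nabla U|\le CR$ there. With Lemma~\ref{approx}, this bounds $(u_k-U)/\kappa$ in $L^2(B_R)$ by a power of $R$. In \eqref{lifted} we have $j=1-\kappa H\cdot z+o(\kappa)$, $g_{ab}=\delta_{ab}+O(\kappa)$ and $A_a=O(\kappa^2)$, smoothly on compact sets. So the Laplacian of $U$ in these coordinates is $W'(U)-\kappa H\cdot\nabla U+o(\kappa)$. Apply Lemma~\ref{lift}(b) to the difference, and then Lemma~\ref{nodal}. The graph function in Fermi coordinates is $h-\gamma_2+O(\kappa^2)$.
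\end{proof}

We write $A$ for the second fundamental form of a nodal set.

\begin{proposition}\label{improve}
Let $u_k$ be critical for $E_{\eps_k}$ in a fixed ball about $0\in Z(u_k)$, with $\eps_k\to0$. Let $\Gamma_k$ be empty or converge smoothly to an affine $(n-2)$-plane. Suppose the $Z(u_k)$ are smooth single graphs with boundary $\Gamma_k$ and bounded curvature, which converge in $C^1$ to a hyperplane or half-hyperplane. Then $|A_k|(0)\to0$.
\end{proposition}

\begin{proof}
Taking a product with $\R$, we may assume $m\ge2$. Rescale by $1/\eps_k$, rotate, and drop the index $k$. After passing to a subsequence, \eqref{H} holds with $\kappa=\eps_k$, $\Lambda=c/\kappa$, $\delta\to0$ and $D^j\gamma=o(\kappa^{j-1})$. Either $\Gamma=\emptyset$ or $d=o(\Lambda)$. We must show that $D^2h(0)=o(\kappa)$. If $d$ stays bounded, we move the origin to the nearest point of $\Gamma$ and prove instead that $D^2h=o(\kappa)$ locally uniformly. So we may assume that $d\to\infty$ or $d=0$.

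\emph{Step 1: An equation for $h$.} Let $\chi(t)$ cut off between $\Lambda$ and $2\Lambda$, and put
\[J(x')=-\int\chi\,\langle u_t,\nabla_{x'}u\rangle\,dt .\]
By $\Div T=0$ and Lemma~\ref{decay}, $\Div J=O(e^{-c\Lambda})$ in $\{\hat s>0\}$. With $b$ in place of $u$, the integral becomes
\[\nabla h\int\chi U_t^2\,dt-\nabla\hat s\int\chi U_tU_s\,dt .\]
The last integral is $O(e^{-c\Lambda})$, because $U_tU_s$ is odd in $\hat t$. The first equals $\sigma_0$ up to an error $O\big((1+\log_+\hat s^{-1})e^{-c\hat s}+e^{-c\Lambda}\big)$. By Lemma~\ref{approx} and the Cauchy--Schwarz inequality,
\[\int_{B_R\cap\{\hat s>0\}}|J-\sigma_0\nabla h|\le CR^m\er(R).\]
Now use $(\hat s-d,y)$ as coordinates, so that the domain becomes the half-space $\Pi=\{s>-d\}$. This change preserves volume, and the errors it creates are $O(|\nabla\gamma_1||\nabla h|)=O(\er(R))$. Integrating the exponentially small term in $s$, we obtain, with $\Lambda'=\Lambda/2$,
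\[\Delta h=\Div F\ \text{ in }\Pi\cap B_{\Lambda'},\qquad h=\gamma_2\ \text{ on }\partial\Pi,\qquad\int_{\Pi\cap B_R}|F|\le CR^m\er(R)\]
for $1\le R\le\Lambda'$. By approximation, the equation holds against Lipschitz test functions vanishing on $\partial\Pi$.

\emph{Step 2: The curvature at large scales.} The Green function $\mathcal G$ of $\Pi$ satisfies $|D_x^j\nabla_\xi\mathcal G(x,\xi)|\le C|x-\xi|^{1-m-j}$. Let $h_2$ be the Green potential of $\Div(F1_{B_{\Lambda'}})$. Then $h-h_2$ is harmonic with boundary values $\gamma_2$, and its mean absolute value on $\Pi\cap B_{\Lambda'}$ is $o(\Lambda)$. Boundary estimates for harmonic functions give $D^2(h-h_2)=o(\kappa)$ on $\Pi\cap B_{\Lambda'/2}$.

Fix $R\ge1$. The part of $F$ in $B_{2R}$ contributes at most $CR\,\er(2R)$ to the mean of $|h_2|$ on $\Pi\cap B_R$. The rest contributes a function whose Hessian on $\Pi\cap B_R$ is at most
\[C\sum_{2^jR\le\Lambda}\frac{\er(2^jR)}{2^jR}\le C\kappa R^{-1/2}+C\delta^{1/2}\kappa .\]
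So any local uniform limit $h_\infty$ of $h/\kappa$ satisfies
\begin{equation}\label{subquad}
\inf_{\ell\text{ affine}}R^{-m}\int_{B_R}|h_\infty-\ell|\le CR^{3/2}\qquad(R\ge1),
\end{equation}
where the integral is taken over the domain of $h_\infty$.

\emph{Step 3: The curvature at unit scale.} Suppose $d\to\infty$. Trivialise $L$ near $0$, so that $U(s+d,t)\to g(t)$. By Lemma~\ref{approx}, $(u-U(s+d,t))/\kappa$ subconverges smoothly to a solution $w$ of $\Delta w=W''(g)w$ of polynomial growth. Then $h/\kappa$ converges smoothly to $h_\infty=-w|_{t=0}/g'(0)$. This is a polynomial by Lemma~\ref{jacobi}, and it is affine by \eqref{subquad}.

Suppose $d=0$. Lemma~\ref{linearise} applies with $H=0$, so $h/\kappa\to h_\infty=-w/U_t$ smoothly, where $\mathcal Lw=0$. By Lemma~\ref{jacobi}, $w$ is a polynomial in $y$. The coefficient of a monomial $y^\alpha$ of top degree is itself a Jacobi field, hence equal to $c_\alpha U_\theta$. It contributes $-c_\alpha sy^\alpha$ to $h_\infty$. Suppose $|\alpha|\ge1$, and take finite differences of step comparable to $R$, once in $s$ and $\alpha$ times in $y$. This kills affine functions and all other terms of $h_\infty$. Averaging and using \eqref{subquad} gives $|c_\alpha|R^{1+|\alpha|}\le CR^{3/2}$, so $c_\alpha=0$. Thus $w$ is a multiple of $U_\theta$, and $h_\infty$ is linear.

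In both cases $D^2h/\kappa\to0$ locally uniformly.
\end{proof}

\section{Regularity of nodal sets}\label{regularity}

We use Wang's theorem \cite[Theorem 11.1]{Wa}: an entire scalar solution with $|u|<1$ and $\lim_{R\to\infty}\Theta(u,0,R)\le1$ is a heteroclinic $g(e\cdot x+c)$. We also need the interior counterpart of Theorem~\ref{main}. It is essentially known from \cite{Wa,WW}, and comes out of the same proof.

\begin{proposition}\label{interior}
Theorem~\ref{main} also holds when $\Gamma=\emptyset$, $u(0)=0$ and $\Theta(u,0,1)\le1+\delta$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{interior}, and of Theorem~\ref{main} assuming Theorem~\ref{liouville}]
Let $u_k$ satisfy the hypotheses with $\delta_k\to0$, and put $Z_k=Z(u_k)$. It suffices to prove the conclusion along a subsequence. Lemma~\ref{compact} applies in $B_1$. If $\Gamma_k=\emptyset$, we set $\rho_k=\infty$ below, and Theorem~\ref{liouville} is not used.

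\emph{Step 1: Blow-ups.} Let $x_k\in Z_k\cap\bar B_{3/4}$, let $\rho_k=\dist(x_k,\Gamma_k)$, and let $p_k\in\Gamma_k$ be a nearest point. If $\rho_k\to0$, then \eqref{mono} gives $\limsup\Theta(u_k,p_k,\lambda_k)\le\frac12$ whenever $\eps_k\ll\lambda_k\ll1$. If $\rho_k\gg\eps_k$, apply Lemma~\ref{compact} in $B_{4\rho_k}(p_k)$, or in $B_1$ when $\rho_k$ stays away from $0$. With \eqref{monoint}, this gives $\limsup\Theta(u_k,x_k,\lambda_k)\le1$ whenever $\lambda_k\ll\min\{\rho_k,1\}$. There are two consequences.

First, for $\eps_k\ll\lambda_k\ll1$, the rescalings about $x_k$ at scale $\lambda_k$ subconverge as in Lemma~\ref{compact} to a hyperplane or half-hyperplane of multiplicity one.

Second, the rescalings at scale $\eps_k$ subconverge smoothly, after lifting, to an entire solution. If $\rho_k/\eps_k\to\infty$, it is a heteroclinic by Wang's theorem. Otherwise it is a rigid motion of $U$, by \eqref{mono} and Theorem~\ref{liouville}. By Lemma~\ref{nodal}, $Z_k\cap\bar B_{3/4}$ is a smooth hypersurface with boundary $\Gamma_k$, and $\eps_k\sup|A_k|\to0$ there.

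\emph{Step 2: One sheet.} Suppose that at one of the scales $\lambda_k\gg\eps_k$ above, or at scale $1$, the curvature of $Z_k$ is bounded. Hausdorff convergence then forces the tangent planes to converge, so $Z_k$ is locally a union of graphs over the limiting plane.

In the half-hyperplane case, the number of sheets changes by one across the projection of $\Gamma_k$ and is zero on one side. In the hyperplane case, Step 1 shows that the $K\eps_k$-neighbourhoods of different sheets are disjoint for every fixed $K$ and large $k$. It also shows that each sheet carries energy at least $\sigma_0-o(1)$ per unit area. In both cases there is exactly one sheet, and Proposition~\ref{improve} applies.

\emph{Step 3: The curvature bound.} Suppose the maximum of $(\frac34-|x|)|A_k|(x)$ tends to infinity, and let it be attained at $x_k$. Put $\lambda_k=1/|A_k|(x_k)$, so that $\eps_k\ll\lambda_k\ll1$. After rescaling, $|A_k|\le2$ on balls exhausting $\R^n$, and $|A_k|(0)=1$. This contradicts Step 2. So the curvature is bounded in $B_{5/8}$. Applying Step 2 at scale $1$, about arbitrary points of $Z_k\cap \bar B_{1/2}$, we find that $Z_k\cap B_{1/2}$ is a single graph whose slope and curvature tend to $0$ uniformly.
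\end{proof}

\begin{proof}[Proof of Theorem~\ref{liouville}]
\emph{Step 1: The angle function.} By \eqref{mono}, $\Theta(u,p,R)\le\frac12+CR^{-1/2}$ for all $p\in\Gamma_0$ and $R\ge1$. Apply Lemma~\ref{compact} in large balls $B_R(p)$, and Proposition~\ref{interior} at nodal points with $r$ comparable to $R$. We obtain $K$ such that each circle about $\Gamma_0$ of radius $r\ge K$ contains exactly one zero, and
\[Z(u)\cap\{r\ge K\}=\{\theta=\phi(r,y)\},\qquad r|\nabla\phi|\le1,\qquad|A|\le C/r,\]
for a real-valued function $\phi$. By Lemma~\ref{planes}, it suffices to prove that $\phi$ tends to a constant as $r\to\infty$, uniformly in $y$.

\emph{Step 2: A conservation law.} The field $T\partial_\theta$ is divergence-free. Integrating in $\theta$ gives
\[\Div_{r,y}(rJ)=0,\qquad J(r,y):=-\int_0^{2\pi}\langle u_\theta,\nabla_{r,y}u\rangle\,d\theta .\]
By Lemma~\ref{lift}, $J$ is bounded for bounded $r$. For large $r$, let $\nu$ be the unit normal to $Z(u)$ at the zero on the circle, with $\nu_\theta>0$. On an arc of length comparable to $\log^2r$ about this zero, use \eqref{profile} with $\kappa=C/r$. On the rest of the circle use Lemma~\ref{decay}. With $l$ denoting arclength,
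\[J=-\nu_{r,y}\int_\R g'(l\nu_\theta)^2\nu_\theta\,dl+O(r^{-3/4})=\frac{\sigma_0\,r\nabla\phi}{\sqrt{1+r^2|\nabla\phi|^2}}+O(r^{-3/4}).\]

\emph{Step 3: Convergence of the angle.} Extend $\phi$ by $\phi(K,y)$ for $r<K$. Regard $r$ as the radial variable of $\R^3$, so that $\phi$ is defined on $\R^3\times\R^{n-2}$. In this space $J/r$ is divergence-free off the axis. It is locally square integrable, so it is also weakly divergence-free across the axis. Thus
\[\Div(a\nabla\phi)=\Div G,\qquad a=\frac{\sigma_0}{\sqrt{1+r^2|\nabla\phi|^2}},\qquad|G|\le C\min\{r^{-1},r^{-7/4}\},\]
and $a$ lies between positive constants. For a ball $B_R(p)\subset\R^{n+1}$ centred on the axis, $\int_{B_R(p)}|G|^2\le CR^{n-2}$. The quantity $D(R)=R^{1-n}\int_{B_R(p)}|\nabla\phi|^2$ is bounded, since $r|\nabla\phi|\le1$.

Compare $\phi$ with the solution of $\Div(a\nabla v)=0$ having the same boundary values on $\partial B_R(p)$. The De Giorgi--Nash estimate gives $\alpha>0$ such that
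\[D(\lambda R)\le C\lambda^{2\alpha}D(R)+C\lambda^{1-n}R^{-1}\qquad(0<\lambda<1).\]
Fix $\lambda$ with $C\lambda^{2\alpha}\le1/2$ and iterate inwards from infinity. This gives $D(R)\le C/R$, uniformly in $p$. By Poincar\'e's inequality, the means of $\phi$ over $B_R(p)$ converge at rate $R^{-1/2}$ to a constant $\phi_\infty$, which does not depend on $p$. The mean of $|\phi-\phi_\infty|^2$ over $B_R(p)$ is then at most $C/R$. Together with $r|\nabla\phi|\le1$, this gives $\phi\to\phi_\infty$ uniformly as $r\to\infty$.
\end{proof}

\subsection{Convergence to the limit interface}

\begin{proof}[Proof of Theorem~\ref{conv}]
\emph{Parts (i) and (ii).} Fix a small $\eta$, and let $\Theta_n=\frac12+\delta(n,\eta)$. Theorem~\ref{main} applies in a small ball about $p$ for all large $k$. By Lemma~\ref{decay}, the $Z(u_k)$ have the same Hausdorff limit as the sets $\{|u_k|\le1/2\}$. So they converge in $C^{1,\alpha}$ to $\Sigma=\supp\|V\|$, which is a $C^{1,1}$ graph with boundary $\Gamma$. By \eqref{profile} and Lemma~\ref{decay}, the multiplicity is one. Stationarity and Schauder theory show that $\Sigma$ is minimal and smooth up to $\Gamma$.

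\emph{The constant $3/2$.} Taking a product with $\R$ if $n=2$, we assume $n=3$. We show that a density $\Theta<3/2$ must equal $1/2$. Let $\mathbf C$ be a varifold tangent at $p$. It is a cone \cite[Lemma 4.3]{GL}, and a limit of rescalings of the $u_k$. The sum of $\mathbf C$ and its reflection in $T_p\Gamma$ is a stationary cone in $\R^3$, by \cite[3.2]{Al}. Its vertex density is $2\Theta<3$, so $\mathbf C$ has density less than $3$ off $T_p\Gamma$.

Away from the two poles, the link of $\mathbf C$ is a locally finite geodesic network \cite{AA}. By the parity statement of \cite{HT}, the multiplicities of the edges at each vertex have even sum. This sum is less than $6$, so it is $2$ or $4$. Two or four unit vectors in a plane with zero sum form opposite pairs. The link is therefore a union of great circles and meridians, of total length $2\pi\Theta<3\pi$. Parity on a generic circle of latitude shows that the number of meridians is odd. Hence the link is one meridian, and $\Theta=1/2$.

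\emph{Part (iii).} Suppose $Z(u_k)\to\Sigma$ in $C^2$ near $p$. Rescale about $p$ and apply Lemma~\ref{linearise} with $\kappa=\eps_k$. Then $H=(H_s,H_t)$ is the mean curvature vector of $\Gamma$ at $p$, and we must show $H_t=0$. The functions $h/\kappa$ converge to the quadratic Taylor polynomial of $\Sigma$, which is harmonic. So $(h-\gamma_2)/\kappa$ converges to a quadratic form which vanishes on $\{s=0\}$ and has Laplacian $-H_t$. That is, for some $\beta\in\R^{n-2}$,
\[w=\big(\tfrac12H_ts^2+s\,\beta\cdot y\big)U_t\quad\text{on }P.\]
The second $y$-derivatives of $w$ are Jacobi fields vanishing on $P$, so they vanish by Lemma~\ref{coercive}. Hence $w_0=w|_{y=0}$ solves $\mathcal Lw_0=H\cdot\nabla U$ in the plane. A direct computation gives
\[\mathcal L\big(\tfrac12s^2U_t-stU_s\big)=U_t-2tU_{ss}.\]
Let $v$ be the odd part of $w_0-H_t(\frac12s^2U_t-stU_s)$. Then
\[\mathcal Lv=2H_t\,tU_{ss},\qquad v=0\ \text{ on }\{t=0\},\qquad v_t=0\ \text{ on }P,\]
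the last because $v_t$ is an even section. The odd part of $w_0$ has a smooth odd lift and is $O(s^{3/2})$ on $P$, so its lift has no linear term. Thus $v=O(r^{3/2})$ and $\nabla v=O(r^{1/2})$ at $0$. By \eqref{weighted}, $v$ decays exponentially at infinity.

Apply Green's identity to $v$ and $U_t$ in $\{t>0\}$. All boundary terms vanish, since $U_t=0$ on $N$. Integrating by parts in $s$ and then in $t$,
\[0=2H_t\int_{t>0}tU_tU_{ss}=-2H_t\int_{t>0}tU_{st}U_s=H_t\int_{t>0}U_s^2 .\]
Since $U_s\not\equiv0$, we conclude that $H_t=0$.
\end{proof}

\section{Minimizing sections and Plateau's problem}

We use the following facts. Away from $\Gamma$, a limit of minimizers has multiplicity one and is smooth outside a set of dimension at most $n-8$ \cite[Proposition 6.5]{GL}. In any open set over which $L$ is trivial, it is a locally perimeter-minimizing boundary \cite{Mo}.

\begin{proof}[Proof of Theorem~\ref{plateau}]
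Let $S$ consist of the interior singular points of $\Sigma$ and the points of $\Gamma$ with density greater than $1/2$. By Theorem~\ref{conv} and Proposition~\ref{interior}, $S$ is closed and the stated convergence holds away from it.

By the standard stratification (see \cite{Wh}), every $p\in\Gamma$ outside a set of dimension at most $n-4$ has a tangent cone which is invariant along an $(n-3)$-dimensional subspace of $T_p\Gamma$. We show that such a cone is a half-hyperplane, following \cite[Sections 5 and 6]{GL}. It is a limit of rescaled minimizers. It is smooth off $T_p\Gamma$, as its singular set would otherwise have dimension at least $n-2$. So the link of its cross-section in $\R^3$ consists of disjoint great circles and meridians, and by parity the number of meridians is odd. In particular there are no great circles.

If there are three or more meridians, two adjacent half-hyperplanes bound a wedge of angle $\alpha\le2\pi/3$. Let $e$ be its bisector, and remove from the wedge the set $\{\tau<z\cdot e<1,\ |y|<R\}$. This perturbation is compactly supported in a slightly wider open wedge, over which $L$ is trivial. It changes the perimeter by
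\[\frac{2\omega_{n-2}R^{n-2}}{\cos(\alpha/2)}\Big((1+\tau)\sin\frac\alpha2-(1-\tau)\Big)+O(R^{n-3}),\]
which is negative for small $\tau$ and large $R$. This contradiction proves that $\dim(S\cap\Gamma)\le n-4$. In particular, $S=\emptyset$ when $n=3$.

If $\Gamma$ lies in a strictly convex hypersurface, the density is $1/2$ along $\Gamma$, by the proof of \cite[Proposition 6.6]{GL}. So $S=\emptyset$ when $n\le7$. In both cases $\Sigma$ solves Plateau's problem, by \cite[Lemma 6.8]{GL}.

No nodal points escape to infinity. Otherwise translates of $u_k$ would produce a nonzero stationary integral varifold of finite mass in $\R^n$, contradicting monotonicity. So every sequence of minimizers with $\eps_k\to0$ has a subsequence whose nodal sets converge globally in $C^{1,\alpha}$, with bounded curvature, to a solution of Plateau's problem. Compact hypersurfaces with the same boundary which are $C^1$-close are isotopic relative to it. The existence of $\eps_0$ and $C$ follows by contradiction.
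\end{proof}

Theorem~\ref{conv}(iii) does apply to minimizers. Let $\Gamma$ consist of two nearby congruent coaxial circles in $\R^3$. If the curvature vector were everywhere tangent to $\Sigma$, then by unique continuation $\Sigma$ would consist of two flat discs. But the cylinder between the circles has less area.

\section{Stable sections in dimension 2}\label{stablesec}

\begin{proposition}
The section $Y$ is stable.
\end{proposition}

\begin{proof}
The lift $\tilde Y$ is odd and vanishes on three lines, so it is $O(|\zeta|^3)$. Hence the derivatives of $Y$ are bounded Jacobi fields in $W^{1,2}_{\rm loc}$, and the maximum principle following Lemma~\ref{coercive} applies to them.

On the boundary of $\{0<\theta<2\pi/3\}$ we have $Y_s\ge0$, so this holds inside. On the boundary of $\{0<\theta<\pi/3\}$ the derivative in the direction $e^{5\pi i/6}$ is nonnegative, and it vanishes on the edge $\theta=\pi/3$ by symmetry. So it is nonnegative inside. Thus $\arg\nabla Y\in[\pi/3,\pi/2]$ for $0<\theta<\pi/3$. Even reflection gives $\arg\nabla Y\in[\pi/6,\pi/3]$ for $\pi/3<\theta<2\pi/3$. Odd reflection then gives $\arg\nabla Y\in[0,\pi/6]$ for $2\pi/3<\theta<\pi$.

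Therefore $Y_s,Y_t\ge0$ in $\{t>0\}$. By symmetry and the strong maximum principle, $Y_s$ has no zeros off $P$ and $Y_t$ has none off $N$. Now apply \eqref{ground} to the even and odd parts of a test section.
\end{proof}

For the converse we use two interior results. Bounded stable entire solutions in $\R^2$ are $\pm1$ or heteroclinic \cite{BCN,GG}. Consequently, by \cite[Theorem 1.1 and Corollary 1.3]{WW}, the nodal set of a solution with $|u|\le1$ which is stable in a large disc of radius $R$ has curvature at most $CR^{-3/2}$ in the disc of half the radius.

\begin{proof}[Proof of Theorem~\ref{stable}]
Let $u$ be stable, so that $u\not\equiv0$ and $|u|<1$. Translates of $u$ going to infinity subconverge to $\pm1$ or a heteroclinic. Hence, for each $\tau>0$, $|\nabla u|$ is bounded below on $\{|u|\le1-\tau\}$ outside a compact set. By \eqref{lifted} and unique continuation, $\tilde u=\operatorname{Re}(c\zeta^k)+O(|\zeta|^{k+1})$ with $c\ne0$ and $k$ odd.

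\emph{Step 1: Nodal sets of derivatives.} Let $e$ be a unit vector and $f=\partial_eu$. The leading term of $f$ at $0$ is a nonzero multiple of $\operatorname{Re}(ce\,z^{k/2-1})$. So $|k-2|$ nodal arcs of $f$ leave the origin.

Let $D$ be a component of $\{f\ne0\}$ with $f1_D\in W^{1,2}_{\rm loc}(\R^2)$. For logarithmic cutoffs $\chi_R$, the second variation satisfies
\[Q(\chi_Rf1_D)=\int_Df^2|\nabla\chi_R|^2\to0.\]
As $Q\ge0$, the Cauchy--Schwarz inequality shows that $f1_D$ is a Jacobi field. By unique continuation, $D$ is the only component. If $k\ge3$, every component satisfies the hypothesis on $D$. If $k=1$, only one component accumulates at $0$, and all others satisfy it. In either case $\{f\ne0\}$ is connected.

The set $Z_e=\{f=0\}$ is a locally finite graph in $\R^2\setminus\{0\}$ without endpoints, and at least four edges meet at each of its critical points. Since its complement is connected, $Z_e\cup\{0,\infty\}$ contains no cycle. So $Z_e$ is a single arc from $0$ to $\infty$, on which $\nabla f\ne0$. In particular, $k\in\{1,3\}$.

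\emph{Step 2: $u$ has no critical points.} Suppose $\nabla u(x_0)=0$ with $x_0\neq0$, and trivialise $L$ near $x_0$. Then $x_0\in Z_e$ for every $e$, and the rotation of $D^2u(x_0)e$ by $\pi/2$ is a nonzero tangent to $Z_e$. Let $O\subset S^1$ be the set of $e$ for which this tangent points along $Z_e$ towards $0$. In the coordinates $(r^{1/2},\theta)$, the function $r^{1-k/2}f$ is smooth up to $r=0$ and vanishes transversally. So the compact arc from $x_0$ to $0$ persists under small changes of $e$, and $O$ is open. But $Z_{-e}=Z_e$, so $S^1$ is the disjoint union of $O$ and $-O$. This is impossible.

\emph{Step 3: $Z(u)$ consists of $k$ arcs from $0$ to $\infty$.} There are $k$ nodal arcs leaving $0$. None returns, since a bounded nodal domain would contain a critical point. In any component $D$ of $\{u\ne0\}$, the flow of $\nabla|u|/|\nabla u|^2$ is complete on $\{\tau\le|u|\le1-\tau\}$ for every $\tau>0$. It identifies $D$ with $(D\cap\{|u|=\tau\})\times(0,1)$, so these level sets are connected.

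Suppose $\ell$ is a further nodal curve and $D$ is adjacent to it. Near $\ell$, $|\nabla u|$ is bounded below. For small $\tau$, flowing $\ell$ into $D$ gives a component of $D\cap\{|u|=\tau\}$, hence all of it, and this lies within $C\tau$ of $\ell$. So $\partial D\subset\ell$. The union of $\ell$ and its adjacent domains is then open and closed in $\R^2$ and omits $0$, a contradiction.

\emph{Step 4: The ends.} Each arc has curvature $O(r^{-3/2})$. So $r^2$ is eventually uniformly convex along it, its total curvature at infinity is finite, and its tangent converges to a unit vector $e_j$. If $k=1$, Lemma~\ref{planes} shows that $u$ is a rotation of $\pm U$.

Let $k=3$. Then $T$ is bounded near $0$, so the fluxes of $T$ and of $T\partial_\theta$ through circles about $0$ vanish. On a large circle, each arc contributes $\sigma_0e_j+o(1)$ to the first flux, by convergence to the heteroclinic and Lemma~\ref{decay}. Hence $\sum e_j=0$, and the $e_j$ make angles $2\pi/3$.

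Consider a normal segment of length $r/10$ centred at a point $x$ of the $j$th arc, where the unit tangent is $\mathbf t$. By Lemma~\ref{decay}, both fluxes through it converge exponentially as $r\to\infty$. By \eqref{profile}, with $\kappa=Cr^{-3/2}$, they equal $\sigma_0\mathbf t+O(r^{-5/4})$ and $\sigma_0\,x\wedge\mathbf t+O(r^{-1/4})$. Thus $\mathbf t=e_j+O(r^{-5/4})$, and the arc is asymptotic to a line $\ell_j=\{x\wedge e_j=b_j\}$, where $\sum b_j=0$. This last identity says that the three lines pass through a common point $o$.

\emph{Step 5: The arcs are straight.} We move lines parallel to one end, in the manner of \cite{Gu}. After an isometry fixing $0$, we may assume that $e_1=(1,0)$, $e_2=e^{2\pi i/3}$ and $o_t\le0$. Let $v=|u|$ on the two nodal domains adjacent to the first arc, and $v=-|u|$ on the third. Then $v$ is a Lipschitz subsolution in $\R^2$ and a solution off the first arc. Let $H_\lambda=\{t>\lambda\}$, with reflection $x\mapsto x^\lambda$. We claim that, for every $\lambda>0$,
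\[v_\lambda(x):=v(x)-v(x^\lambda)\ge0\text{ in }H_\lambda,\quad\text{and the first arc misses }\overline{H_\lambda}.\]

As in Lemma~\ref{planes}, if $v_\lambda$ is negative somewhere, then it is negative at a point where $v(x)\le0.9$ and $v(x^\lambda)\ge-0.9$. Let $x_j$ be such points for $\lambda_j\to\lambda_0\in(0,\infty]$. We first show that $x_j$ cannot tend to infinity. Let $d_2=(x-o)\cdot e^{i\pi/6}$ be the signed distance to $\ell_2$. The corresponding signed distance from $x^\lambda$ to $\ell_3$ is $d_2(x)-(\lambda-o_t)$. So if $x_j\to\infty$, then along a subsequence one of the following holds.
\begin{enumerate}[(a)]
\item $\lambda_0<\infty$ and $x_j$ stays at bounded distance from $\ell_1$. Near $x_j$, $v$ approaches $g(|t-o_t|)$, and $\lambda_0>o_t$.
\item $x_j$ stays at bounded distance from both $\ell_2$ and $\partial H_{\lambda_j}$. Near $x_j$, $v$ approaches $g(d_2)$, which has positive $t$-derivative.
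\item $\lambda_0<\infty$ and $d_2(x_j)\to d\in\R$. Then $v_{\lambda_j}(x_j)\to g(d)-g(d-\lambda_0+o_t)>0$.
\end{enumerate}
In (a) and (b) the convergence is $C^1$ near $\partial H_{\lambda_j}$. Each case contradicts $v_{\lambda_j}(x_j)<0$. In particular, the claim holds for large $\lambda$.

Suppose it holds for all $\lambda>\lambda_0>0$. Then $v_{\lambda_0}$ is a nonnegative supersolution of a linear equation in $H_{\lambda_0}$. It is nonzero at infinity along $\ell_2$, so it is positive. The first arc cannot touch $\partial H_{\lambda_0}$. Indeed, near such a point $u(x)+u(x^{\lambda_0})$ would be a nonnegative solution of a linear equation with an interior zero, exactly as in Lemma~\ref{planes}. Hopf's lemma then gives $v_t>0$ on $\partial H_{\lambda_0}$. This rules out bounded sequences $x_j$ as well. As the first arc is asymptotic to $\{t=o_t\}$, the claim persists for $\lambda$ slightly below $\lambda_0$, and so it holds for all $\lambda>0$.

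Letting $\lambda\to0$, we find that $v_0$ is a nonnegative supersolution in $H_0$. It is $O(r^{3/2})$ at the boundary point $0$, so $v_0\equiv0$ by Hopf's lemma. Thus $v$ is a solution on both sides of $\{t=0\}$, and the first arc lies on this line. The same applies to the other two arcs. Hence $Z(u)$ consists of three half-lines at equal angles, and by Lemma~\ref{coercive}, $u$ is a rotation of $\pm Y$.
\end{proof}

\end{document}
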